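\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Host's theorem for diagonal actions on irreducible quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a probability measure on an irreducible quotient of
$SL_2(\R)\times SL_2(\R)$. Suppose that $\mu$ is invariant and ergodic,
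with positive entropy, for the diagonal flow of the second factor. We
prove that $\mu$ almost every point is equidistributed with respect to
the Haar measure under all the other diagonal flows. Behind this lies a
rigidity property of a single flow: $\mu$ has full Hausdorff dimension in
the direction of the first factor. Both results extend to
$S$-arithmetic quotients of simple groups of any rank, provided that the
leaf-wise measures of $\mu$ charge no proper subvariety.
\end{abstract}

\maketitle

\section{Introduction}

Let $p,q>1$ be multiplicatively independent integers. Take a
$\times p$-invariant and ergodic probability measure on $\R/\Z$ with
positive entropy. Three theorems of increasing strength describe its
behaviour under $\times q$. If it is $\times q$-invariant, then it is the
Lebesgue measure (Rudolph \cite{Ru}, Johnson \cite{Jo}). In any case the
averages of its images under $\times q$ converge to the Lebesgue measure
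(Johnson and Rudolph \cite{JR}). Finally, the $\times q$ orbit of almost
every point is equidistributed. This last statement is due to Host
\cite{Ho} for coprime $p,q$, and to Hochman and Shmerkin \cite{HS} in
general.

On homogeneous spaces the first statement corresponds to the measure
rigidity theorems of Lindenstrauss \cite{L} and of Einsiedler, Katok and
Lindenstrauss \cite{EKL}. From them Shi \cite{Shi} deduced several
versions of the second. One of these, Corollary 4.6 of \cite{Shi}, is a
partial answer to Conjecture 9.2 of Einsiedler \cite{E}. It concerns
irreducible quotients of $SL_2(\R)\times SL_2(\R)$ and assumes that no
mass escapes. We prove the third statement on these quotients.

Let $\Gamma$ be a lattice in $G$. We let $G$ act on $X=G/\Gamma$ from the
left, and write $m_X$ for the invariant probability measure. A point $x$
is \emph{equidistributed} under a one-parameter subgroup $c_t$ if
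\[
\lim_{T\to\infty}\frac1T\int_0^T f(c_tx)\dd t=\int_X f\dd m_X
\qquad\text{for all }f\in C_c(X).
\]
A measure $\mu$ on $X$ lifts to a right $\Gamma$-invariant measure on
$G$, denoted by $\tilde\mu$.

\begin{theorem}\label{thm:host}
Let $\Gamma$ be an irreducible lattice in $G=SL_2(\R)\times SL_2(\R)$,
and put
\[
a_t=\mathrm{diag}(e^t,e^{-t})\times\mathrm{Id},\qquad
b_t=\mathrm{Id}\times\mathrm{diag}(e^t,e^{-t}).
\]
Let $\mu$ be a probability measure on $X$ which is invariant and ergodic
for the flow $b_t$, with $h_\mu(b_1)>0$. Then $\mu$ almost every $x$ is
equidistributed under all of the flows $a_{\pm t}b_{st}$, $s\in\R$. In
particular
\begin{equation}\label{eq:average}
\lim_{T\to\infty}\frac1T\int_0^T a_t\mu\dd t=m_X .
\end{equation}
\end{theorem}

Thus non-escape of mass holds automatically. The theorem also contains
Lindenstrauss's classification of positive entropy measures for the full
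diagonal group on $X$, which is not used in the proof.

Orbits of typical points of singular measures have been studied in
\cite{EFS,HS,SW,BHZ}. In those works the measure is spread along the
leaves that the flow expands. Here $a_t$ commutes with the groups that
carry the entropy of $\mu$, and nothing is assumed about $\mu$ in the
first factor. We show that its size in that factor is forced by the
entropy, however small the entropy is.

\begin{theorem}\label{thm:dim}
Let $\mu$ be as in Theorem \ref{thm:host}. Then
$\tilde\mu(Z\times SL_2(\R))=0$ for every set $Z\subset SL_2(\R)$ of
Hausdorff dimension less than $3$.
\end{theorem}

The general form of these results needs more notation. Let $F$ be a
number field, and let $\mathbf G$ be a simply connected, absolutely almost
simple $F$-group. Let $S$ be a finite set of places at which $\mathbf G$
is isotropic, containing all such archimedean places. Let $\mathcal O_S$
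be the ring of elements of $F$ that are integral at the finite places
outside $S$. Take
\[
G=\prod_{v\in S}\mathbf G(F_v),\qquad
\Gamma<G\text{ commensurable with }\mathbf G(\mathcal O_S).
\]
Fix distinct $v_1,v_2\in S$ with $v_1$ real. Put $G_1=\mathbf G(\R)$ at
the place $v_1$, $k=F_{v_2}$ and $G_2=\mathbf G(k)$. Write
$G=G_1\times L$, so that $G_2$ is a factor of $L$.

Let $b\in G_2$ be a non-central element of a $k$-split torus. We assume
that $b$ is of class $\mathscr A$, which means that distinct eigenvalues
of $\Ad b$ have distinct absolute values. Let $U^+$ and $U^-$ be the
horospherical subgroups expanded and contracted by $b$. We call a
$b$-invariant measure \emph{non-degenerate} if almost all of its leaf-wise
measures on $U^+$ and on $U^-$ vanish on every proper $k$-subvariety.

\begin{theorem}\label{thm:general}
Let $\mu$ be a $b$-invariant, ergodic and non-degenerate probability
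measure on $X$. Let $a_t$ be a non-trivial $\R$-diagonalizable
one-parameter subgroup of $G_1$.
\begin{enumerate}
\item If $Z\subset G_1$ has Hausdorff dimension less than $\dim G_1$, then
$\tilde\mu(Z\times L)=0$.
\item $\mu$ almost every point is equidistributed under $a_t$.
\item Suppose that $v_2$ is archimedean and that $b=b_1$ for a
one-parameter subgroup $b_t$ of $G_2$ which is diagonalizable with
positive eigenvalues. Then $\mu$ almost every point is equidistributed
under all of the flows $a_tb_{st}$, $s\in\R$.
\end{enumerate}
\end{theorem}

Non-degeneracy follows from an explicit lower bound on the entropy (Lemma
\ref{lem:entropy}). For forms of $SL_2$ that bound is just $h_\mu(b)>0$.
Here is an application to the Hecke correspondence. Let $p$ be a prime,
let
\[
X_p=\bigl(SL_2(\R)\times SL_2(\Q_p)\bigr)/SL_2(\Z[1/p]),\qquad
Y=SL_2(\R)/SL_2(\Z),
\]
and let $\mathrm{pr}:X_p\to Y$ be the quotient by $SL_2(\Z_p)$. Orbits of
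$b=\mathrm{Id}\times\mathrm{diag}(p,p^{-1})$ project to paths in the Hecke
trees of $Y$.

\begin{theorem}\label{thm:hecke}
Let $\mu$ be a $b$-invariant and ergodic probability measure on $X_p$
with positive entropy. Then $\mathrm{pr}\,\mu$ vanishes on sets of
Hausdorff dimension less than $3$, and almost every point for
$\mathrm{pr}\,\mu$ is equidistributed under the geodesic flow. If
$Y_0\subset Y$ is compact and has dimension less than $3$, then $b$ has
zero topological entropy on
$\{x:\mathrm{pr}(b^jx)\in Y_0\text{ for all }j\in\Z\}$.
\end{theorem}

For related work on Hecke operators and entropy see Bourgain and
Lindenstrauss \cite{BL} and Aka and Gonen Cohen \cite{AG}.

All of these results rest on Theorem \ref{thm:key}. Each return of a
$b$-orbit to a small set multiplies its $G_1$ coordinate by an element of
$\Gamma$. Up to subexponential errors, long blocks of these elements are
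independent of one another and of the initial coordinate. Arithmeticity
turns their randomness in $G_2$ into non-concentration in $G_1$. The
$L^2$-flattening method of Bourgain and Gamburd \cite{BG} then spreads the
$G_1$ coordinate to full dimension. We use this method in the form
developed in \cite{dS,BdS,BISG}. The independence from the initial
coordinate is an instance of Ledrappier's invariance principle \cite{Le}.
The comparison of an ergodic process with independent blocks was used in
dimension theory by Jordan and Rapaport \cite{JoR}.

The method needs $b$ to centralize a simple factor. It does not treat
regular elements of the diagonal group, or the space
$SL_3(\R)/SL_3(\Z)$.

\section{Preliminaries: Leaf-wise measures and flattening}

We keep the notation of Theorem \ref{thm:general}. Let $\mathfrak g$ be
the Lie algebra of $\mathbf G$ over $F$ and let $d$ be its dimension. Its
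completions at $v_1$ and $v_2$ are $\mathfrak g_1$ and $\mathfrak g_2$.
The components of $g\in G$ in $G_1$ and $G_2$ are $g^{(1)}$ and $g^{(2)}$.
We give $G_1$ a right invariant Riemannian metric and a Haar measure
$|\cdot|$. The letters $C$ and $c$ stand for positive constants which may
change from line to line.

We may assume that $\Gamma\subset\mathbf G(\mathcal O_S)$. Indeed, $\mu$
lifts to the finite cover $G/(\Gamma\cap\mathbf G(\mathcal O_S))$ with the
same leaf-wise measures. The lift has finitely many ergodic components.
They are absolutely continuous with respect to it, hence non-degenerate,
and the conclusions for them imply those for $\mu$.

Let $\mu$ be $b$-invariant and ergodic, let $U=U^+$, and let $\mu_x^U$ be
the leaf-wise measures. We need two standard facts from Sections 6 and 7
of \cite{EL}. They also hold for $U^-$, with $b^{-1}$ in place of $b$.
\begin{itemize}
\item[(L1)] There is a countably generated $\sigma$-algebra $\mathcal A$
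subordinate to $U$ with $\mathcal A\subset b^{-1}\mathcal A$. For almost
every $x$ the map $u\mapsto ux$ is injective, and the atom of $x$ is
$U_xx$, where $U_x$ is a bounded neighborhood of the identity in $U$. The
conditional measure on this atom is the image of a probability measure
$\sigma_x$ proportional to $\mu_x^U|_{U_x}$.
\item[(L2)] Let $B\subset U$ be a compact neighborhood of the identity and
$B_n=b^{-n}Bb^n$. For almost every $x$ and $\mu_x^U$ almost every $u$ we
have $\mu_x^U(B_nu)=e^{-h_\mu(b)n+o(n)}$.
\end{itemize}

Let $\lambda(b)$ be the least positive value of $\log|\alpha|_k$, where
$\alpha$ runs over the eigenvalues of $\Ad b$ and $|\cdot|_k$ is the module
of $k$. The sum of all the positive values, with multiplicity, is
$h_{m_X}(b)$.

\begin{lemma}\label{lem:entropy}
If $h_\mu(b)>h_{m_X}(b)-\lambda(b)$, then $\mu$ is non-degenerate. If
$\mathbf G$ is a form of $SL_2$, this is so whenever $h_\mu(b)>0$.
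\end{lemma}

\begin{proof}
Suppose that a typical $\mu_x^U$ charges a proper subvariety. The variety
is a countable union of compact pieces of $k$-analytic submanifolds of
positive codimension. One of these pieces contains a set $Y$ of positive
measure on which (L2) holds uniformly for $B^{-1}B$. Choose a maximal
disjoint family of sets $B_nu_i$ with $u_i\in Y$. Each has Haar measure
comparable to $e^{-h_{m_X}(b)n}$, and they lie in a neighborhood of the
piece of Haar measure $O(e^{-\lambda(b)n})$. The sets $B_n^{-1}B_nu_i$
cover $Y$, so $h_\mu(b)\le h_{m_X}(b)-\lambda(b)$. The same argument
applies to $U^-$. For forms of $SL_2$ we have $h_{m_X}(b)=\lambda(b)$.
\end{proof}

Let $V$ be a non-trivial irreducible $k$-representation of $\mathbf G$,
with the sup norm in an eigenbasis of $b$. Let $\Lambda_+>\Lambda_-$ be the
largest and smallest absolute values of the eigenvalues of $b$. Let
$\pi^\pm$ be the projections onto the corresponding sums of eigenspaces.
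The next lemma makes non-degeneracy quantitative, in the spirit of the
quasi-decay property of \cite{DFSU}. Whenever a subset of $G$ injects into
$X$, we identify it with its image.

\begin{lemma}\label{lem:decay}
Let $\mu$ be non-degenerate, let $\Omega\subset G$ be a bounded open set
which injects into $X$, and let $\eps>0$. There are $E\subset\Omega$ with
$\mu(\Omega\setminus E)<\eps$ and $C,\kappa>0$ such that
\[
\mu\{g\in E:\|\pi^\pm(g^{(2)}w)\|\le\rho\}\le C\rho^\kappa
\]
for all unit vectors $w\in V$ and all $\rho>0$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $\pi^+$. Put
$\phi(v)=\|\pi^+v\|/\|v\|$. The parabolic subgroup $P^-$ opposite to $U$
preserves $\ker\pi^+$, and $P^-U$ is Zariski dense. As $V$ is irreducible,
the polynomial map $u\mapsto\pi^+(uv)$ is non-zero for each $v\ne0$. By
non-degeneracy and the compactness of the projective space,
\[
\psi(x,\delta)=\sup_{v\ne0}\sigma_x\{u:\phi(uv)\le\delta\}
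\longrightarrow0\quad\text{as }\delta\to0
\]
for almost every $x$. Both $\psi(x,\delta)$ and $U_xU_x^{-1}$ depend only
on the atom of $x$. Choose $\delta>0$ and a compact set $B\subset U$ so
that the $\mathcal A$-measurable set
\[
X_0=\{x:\psi(x,2\delta)\le 1/16,\ U_xU_x^{-1}\subset B\}
\]
has measure greater than $\max(1-\eps,3/4)$. Choose $N$ so that
$|\phi(uv)-\phi(v)|\le\delta$ for all $u\in b^{-N}Bb^N$ and $v\neq0$. Let
$E_0$ be the set of $x\in X_0$ such that
\[
\#\{0\le j<nN: b^jx\in X_0,\ b^{j+N}x\in X_0\}\ge nN/2
\quad\text{for all }n\ge n_0 .
\]
By the ergodic theorem $\mu(E_0)>1-\eps$ when $n_0$ is large.

Fix a typical $x\in X_0$ and any $v\ne0$. On the probability space
$(U_x,\sigma_x)$ let $\mathcal F_j$ be the filtration induced by
$b^{-j}\mathcal A$, and put $\phi_j(u)=\phi(b^juv)$. Let $D_j$ be the event
that $b^jux$ and $b^{j+N}ux$ lie in $X_0$ and that $\{\phi_j\le\delta\}$
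has positive conditional probability given $\mathcal F_{j+N}$. Then
$D_j\in\mathcal F_{j+N}$. By the choice of $N$ we have $\phi_j\le2\delta$
on $D_j$. So the conditional probability of $D_j$ given $\mathcal F_j$ is
at most $1/16$.

Suppose that $n\ge n_0$, $ux\in E_0$ and
$\phi(uv)\le\delta(\Lambda_-/\Lambda_+)^{nN}$. Then $\phi_j(u)\le\delta$ for
all $j<nN$. Hence, almost surely, $D_j$ occurs for at least $n/2$ of the
$n$ indices $j<nN$ in some residue class modulo $N$. This has probability
at most $N2^n16^{-n/2}=N2^{-n}$. Therefore
\begin{equation}\label{eq:leaf}
\sigma_x\{u:ux\in E_0,\ \phi(uv)\le\rho\}\le C\rho^\kappa,
\end{equation}
with $C$ and $\kappa$ independent of $x$, $v$ and $\rho$.

Take $E=E_0\cap\Omega$. If $g,g'\in E$ lie in the same atom, then
$g'=ug\gamma$ with $u\in B$ and with $\gamma$ in the finite set
$\Gamma\cap\Omega^{-1}B^{-1}\Omega$. Apply (\ref{eq:leaf}) to
$v=(g\gamma)^{(2)}w$ for each such $\gamma$, and integrate over the atoms.
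\end{proof}

We now recall the flattening lemma. The group $H$ below is viewed as a
group of matrices through the adjoint representation. We write $P_\delta$
for the normalized indicator function of the $\delta$-ball about the
identity, and $H_0^{(\rho)}$ for the $\rho$-neighborhood of $H_0$.

\begin{theorem}[\cite{BISG}, Lemma 4.1, after \cite{BdS}]\label{thm:flat}
Let $H$ be a connected simple Lie group with trivial center. Given
$\alpha,\kappa>0$, there are $\beta_1,\beta_2>0$ such that the following
holds for all small $\delta$. Let $\sigma$ be a symmetric probability
measure supported in the ball of radius $\delta^{-\beta_1}$ about the
identity. Suppose that $\|\sigma*P_\delta\|_2\ge\delta^{-\alpha}$, and that
$\sigma*\sigma(H_0^{(\rho)})\le\delta^{-\beta_2}\rho^\kappa$ for all
$\rho\ge\delta$ and all proper closed connected subgroups $H_0$. Then
$\|\sigma*\sigma*P_\delta\|_2\le\delta^{\beta_2}\|\sigma*P_\delta\|_2$.
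\end{theorem}

For a probability measure $\sigma$ on $G_1$ put
\[
[\sigma]_\rho=\sup_{W,W'}\sigma\{g:\dist(\Ad(g)W,W')\le\rho\}.
\]
Here $W,W'$ are proper non-zero subspaces of $\mathfrak g_1$ of the same
dimension, and the distance is taken in the Grassmannian. Let
$\check\sigma$ be the image of $\sigma$ under inversion. For measures
supported in a given compact set,
\begin{equation}\label{eq:bracket}
[\sigma*\sigma']_\rho\le\min\bigl([\sigma]_\rho,[\sigma']_{C\rho}\bigr),
\qquad[\check\sigma]_\rho\le[\sigma]_{C\rho}.
\end{equation}

\begin{corollary}\label{cor:flat}
Given $\kappa,\eta>0$, there are $\eps>0$ and $r\in\mathbb N$ such that
the following holds for every compact $B\subset G_1$ and all sufficiently
small $\delta$. Let $\sigma_1,\dots,\sigma_r$ be probability measures on
$B$ with $[\sigma_i]_\rho\le\delta^{-\eps}\rho^\kappa$ for
$\delta\le\rho\le1$. If $Z\subset G_1$ is covered by $\delta^{\eta-d}$
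balls of radius $\delta$, then
$\sigma_1*\dots*\sigma_r(Z)\le\delta^{\eta/4}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:flat} to $H=\Ad G_1$ with $\alpha=\eta/8$. Take
$\eps=\beta_2/2$ and $r=2^{\lceil d/\beta_2\rceil}$. Let $\sigma$ be the
image in $H$ of $\frac1{2r}\sum_i(\sigma_i+\check\sigma_i)$. A proper closed
connected subgroup of $H$ preserves a proper non-zero subspace of
$\mathfrak g_1$, namely its Lie algebra, or any line if the subgroup is
trivial. By (\ref{eq:bracket}), the powers $\sigma^{*j}$ with $j\le r$
satisfy the support and subgroup hypotheses of the theorem.

Since $\|\sigma*P_\delta\|_2\le C\delta^{-d/2}$, repeated squaring brings
the norm below $\delta^{-\alpha}$ within $\lceil d/\beta_2\rceil$ steps.
Further convolution on the left does not increase it. So
$\|\sigma^{*r}*P_\delta\|_2\le\delta^{-\alpha}$, and the Cauchy--Schwarz
inequality gives $\sigma^{*r}(\Ad Z)\le C\delta^{\eta/2-\alpha}$. Finally,
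the image of $\sigma_1*\dots*\sigma_r$ is at most $(2r)^r\sigma^{*r}$.
\end{proof}

\section{Dimension of the transverse measure}

Let $\mu$ be as in Theorem \ref{thm:general}. Fix a bounded open set
$\Omega\subset G$ which injects into $X$ and has $\mu(\Omega)>0$. Let $\nu$
be the normalized restriction of $\mu$ to $\Omega$, and let $\Phi$ be the
first return map of $b$. It is invertible and ergodic for $\nu$. For
$g\in\Omega$ and $\ell\in\Z$ write
\begin{equation}\label{eq:return}
\Phi^\ell g=b^{\tau_\ell(g)}\,g\,\gamma_\ell(g),\qquad
\gamma_\ell(g)\in\Gamma,
\end{equation}
where $\tau_\ell$ is the $\ell$-th return time. On $(\Omega,\nu)$ we have
the stationary process
\[
\omega_j=(\tau_1,\gamma_1)(\Phi^jg),\qquad y_j=(\Phi^jg)^{(1)}\in G_1
\qquad(j\in\Z).
\]
A word $w=(\omega_0,\dots,\omega_{\ell-1})$ determines
$\gamma_\ell=\gamma_1(g)\cdots\gamma_1(\Phi^{\ell-1}g)$. We denote the
$G_1$ component of this element by $\gamma(w)$. Since $b\in L$,
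\begin{equation}\label{eq:cocycle}
y_\ell=y_0\,\gamma(w).
\end{equation}
In particular all the elements $\gamma(w)$ that occur lie in one compact
set.

\begin{theorem}\label{thm:key}
Let $\eta>0$. For each $n$ and each word $w$ of length $2n$, let
$Z_n(w)\subset G_1$ be a set which is covered by $e^{(d-\eta)n}$ balls of
radius $e^{-n}$. Then $\nu$ almost surely there are only finitely many $n$
with
\begin{equation}\label{eq:hit}
y_0\in Z_n(\omega_{-n},\dots,\omega_{n-1}).
\end{equation}
\end{theorem}

The proof needs two lemmas. The return time $\tau_1$ is integrable, and
for each of its values $\gamma_1$ takes at most $Ce^{C\tau_1}$ values. So
$\omega_0$ has finite entropy. Write $\omega_{<j}=(\omega_i)_{i<j}$ and
$h=H(\omega_0\mid\omega_{<0})$.

\begin{lemma}\label{lem:indep}
For almost every $g$, the probability of the word
$(\omega_0,\dots,\omega_{\ell-1})$ of $g$ is $e^{-h\ell+o(\ell)}$. So is
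its conditional probability given $(\omega_{<0},y_0)$.
\end{lemma}

\begin{proof}
The first claim is the Shannon--McMillan--Breiman theorem. For the second,
let $z\in G_1$ be a random element, independent of $g$, with a bounded and
compactly supported density. The process $(\omega_j,zy_j)$ is stationary.
By (\ref{eq:cocycle}), for $j\ge0$ the pairs $(\omega_{<j},zy_j)$ and
$(\omega_{<j},zy_0)$ determine each other. The chain rule gives
\[
\ell\bigl(h-H(\omega_0\mid\omega_{<0},zy_0)\bigr)
=I(\omega_0,\dots,\omega_{\ell-1};zy_0\mid\omega_{<0})\le I(g;zy_0).
\]
The last mutual information is finite, because the conditional densities
of $zy_0$ given $g$ are uniformly bounded and are supported in one compact
set. Letting $\ell\to\infty$, we see that $\omega_0$ and $zy_0$ are
conditionally independent given $\omega_{<0}$.

Now let the support of $z$ shrink to the identity, testing against bounded
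continuous functions of $zy_0$. It follows that $\omega_0$ and $y_0$ are
conditionally independent given $\omega_{<0}$. The conditional probability
in the lemma is therefore
\[
\prod_{j=0}^{\ell-1}\nu(\omega_j\mid\omega_{<j},y_j)
=\prod_{j=0}^{\ell-1}\nu(\omega_j\mid\omega_{<j}),
\]
and the ergodic theorem finishes the proof.
\end{proof}

Let $G_2$ act on $\End(\mathfrak g_2)$ by $M\mapsto\Ad(g)M$. Decompose each
exterior power of this representation into irreducible summands. By
Egorov's theorem and Lemma \ref{lem:decay}, we can fix $E\subset\Omega$
with $\nu(E)\ge3/4$ and the following properties.
\begin{itemize}
\item[(E1)] Both estimates of Lemma \ref{lem:indep} hold uniformly on $E$.
\item[(E2)] $\tau_\ell\le C\ell$ on $E$ for all $\ell\ge1$.
\item[(E3)] The estimate of Lemma \ref{lem:decay} holds on $E$ for each of
the finitely many non-trivial summands $V$.
\end{itemize}
For a word $w$ of length $\ell$ put
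\[
p(w)=\nu\{g\in E\cap\Phi^{-\ell}E:(\omega_0,\dots,\omega_{\ell-1})=w\}.
\]
The measure $\sum_wp(w)\delta_{\gamma(w)}$ on $G_1$ has mass between $1/2$
and $1$. Let $\theta_\ell$ be its normalization.

\begin{lemma}\label{lem:spread}
There are $C_1\ge1$ and $c_1>0$ such that
$[\theta_\ell]_{e^{-C_1\ell}}\le e^{-c_1\ell}$ for all large $\ell$.
\end{lemma}

\begin{proof}
Put $\rho=e^{-C_1\ell}$ and fix $W,W'$. Let $E'$ be the set of
$g\in E\cap\Phi^{-\ell}E$ with
$\dist(\Ad(\gamma_\ell(g)^{(1)})W,W')\le\rho$. We must bound $\nu(E')$, and
may assume that $E'$ is not empty. Let $\Sigma=\gamma_\ell(E')$, and let
$\mathcal R\subset\End(\mathfrak g)$ be the $F$-algebra generated by
$\Ad(\Sigma^{-1}\Sigma)$.

We claim that $\mathcal R\ne\End(\mathfrak g)$ if $C_1$ is large enough.
The algebra $\mathcal R$ is spanned by products of $d^2$ elements of
$\Ad(\Sigma^{-1}\Sigma)$. If the claim fails, $d^2$ such products form a
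basis of $\End(\mathfrak g)$. Let $D\in F^\times$ be its determinant with
respect to a fixed basis. We estimate $D$ at each place.

At $v_1$ the products are bounded and move $W$ by $O(\rho)$. So they lie
within $O(\rho)$ of a hyperplane of $\End(\mathfrak g_1)$, and
$|D|_{v_1}\le C\rho$. By (\ref{eq:return}) and (E2), we have
$|D|_{v_2}\le e^{C\ell}$. At the other places of $S$ the elements of
$\Sigma$ are bounded, again by (\ref{eq:return}). At places outside $S$ the
whole group $\mathbf G(\mathcal O_S)$ is bounded, and at almost all of them
it is integral. The product formula now gives $1\le C\rho e^{C\ell}$, with
$C$ independent of $C_1$. This proves the claim.

The subspace $\mathcal R_k=\mathcal R\otimes_Fk$ of $\End(\mathfrak g_2)$
is proper and contains the identity. It is not $G_2$-invariant, since
$\Ad G_2$ spans $\End(\mathfrak g_2)$ by Burnside's theorem. On the other
hand, $\Ad(\gamma)\mathcal R_k$ is the same subspace for all
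$\gamma\in\Sigma$. The exterior product of a basis of $\mathcal R_k$ thus
has a non-zero component in some non-trivial summand $V$. We obtain unit
vectors $w,w'\in V$ such that $\gamma^{(2)}w$ is a multiple of $w'$ for
every $\gamma\in\Sigma$.

Take $g\in E'$, and put $\tau=\tau_\ell(g)\ge\ell$, $v=g^{(2)}w'$ and
$v'=(\Phi^\ell g)^{(2)}w$. These vectors have bounded norm. By
(\ref{eq:return}), $v'=\alpha\,b^\tau v$ for some $\alpha\in k^\times$.
Applying $\pi^+$ and $\pi^-$ gives
$|\alpha|\Lambda_+^\tau\|\pi^+v\|\le C$ and
$\|\pi^-v'\|\le C|\alpha|\Lambda_-^\tau$. Hence
\[
\|\pi^+(g^{(2)}w')\|\cdot\|\pi^-((\Phi^\ell g)^{(2)}w)\|
\le C(\Lambda_-/\Lambda_+)^\ell .
\]
One of the two factors is at most $Ce^{-c\ell}$. Both $g$ and $\Phi^\ell g$
lie in $E$, and $\Phi$ preserves $\nu$. So (E3) gives
$\nu(E')\le Ce^{-c\ell}$, uniformly in $W$ and $W'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
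Put $\delta=e^{-n}$ and $\kappa=c_1/C_1$. Let $\eps$ and $r$ be given by
Corollary \ref{cor:flat} for the parameters $\kappa$ and $\eta/2$. Fix an
integer $M\ge\max(2,3\kappa/\eps)$.

We first combine $M$ blocks so as to obtain non-concentration at all
scales. Suppose that
\begin{equation}\label{eq:lengths}
\Bigl|\frac{C_1\ell_i}{n}-\frac iM\Bigr|\le\frac1{4M}
\qquad(1\le i\le M),
\end{equation}
and let $\sigma=\theta_{\ell_1}*\dots*\theta_{\ell_M}$. We claim that for
large $n$,
\begin{equation}\label{eq:allscales}
[\sigma]_\rho\le\delta^{-\eps}\rho^\kappa\qquad(\delta\le\rho\le1).
\end{equation}
Write $\rho=\delta^a$. If $a<2/M$, the right hand side is at least $1$.
Otherwise take $i=\lfloor aM\rfloor-1$. Then $C\rho\le e^{-C_1\ell_i}$, so
(\ref{eq:bracket}) and Lemma \ref{lem:spread} give
$[\sigma]_\rho\le e^{-c_1\ell_i}\le\delta^{\kappa(a-3/M)}$. This proves the
claim.

Next we cut the orbit into blocks. Let $J=rM$. Define real numbers
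$s_0<\dots<s_{J+1}$ by $s_J=-2$, $s_{J+1}=2$ and
\[
s_j-s_{j-1}=\frac{i}{C_1M}\qquad
(1\le j\le J,\quad 1\le i\le M,\quad i\equiv j\bmod M).
\]
Call a tuple of integers $(t_0,\dots,t_{J+1})$ admissible if
$|t_j-s_jn|\le n/(8C_1M)$ for all $j$. By the ergodic theorem, for almost
every $g$ and all large $n$ some admissible tuple satisfies
\begin{equation}\label{eq:ends}
\Phi^{t_j}g\in E\qquad(0\le j\le J+1).
\end{equation}
The number of admissible tuples is polynomial in $n$. By the
Borel--Cantelli lemma, it suffices to show that for each of them
(\ref{eq:hit}) and (\ref{eq:ends}) hold together with probability at most
$e^{-cn}$.

Fix an admissible tuple. Let $w_j$ be the word read at the times in
$[t_{j-1},t_j)$, let $\ell_j$ be its length, and let $N=t_{J+1}-t_0$. The
lengths $\ell_1,\dots,\ell_J$ fall into $r$ consecutive groups, each
satisfying (\ref{eq:lengths}). The last word $w_{J+1}$ contains
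$\omega_{-n},\dots,\omega_{n-1}$, and it determines $y_{t_J}^{-1}y_0$. By
(\ref{eq:cocycle}), the event (\ref{eq:hit}) therefore reads
\begin{equation}\label{eq:hit2}
\gamma(w_1)\cdots\gamma(w_J)\in y_{t_0}^{-1}Z'(w_{J+1}),
\end{equation}
where $Z'(w_{J+1})$ is a right translate of one of the sets $Z_n(w)$. As
$y_{t_0}$ is bounded, the set on the right is covered by
$\delta^{\eta/2-d}$ balls of radius $\delta$ when $n$ is large. By
(\ref{eq:allscales}) and Corollary \ref{cor:flat},
\begin{equation}\label{eq:small}
\theta_{\ell_1}*\dots*\theta_{\ell_J}
\bigl(y_{t_0}^{-1}Z'(w_{J+1})\bigr)\le\delta^{\eta/8}.
\end{equation}

It remains to compare the words $w_j$ with independent ones. Fix $\xi>0$
so that $\xi N\le\eta n/16$ for all admissible tuples. Call a word $w$ of
length $\ell$ heavy if $p(w)\ge e^{-(h+\xi)\ell}$. By (E1), at most
$e^{h\ell+o(\ell)}$ words of length $\ell$ have $p(w)>0$. So the
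probability that (\ref{eq:ends}) holds and some $w_j$ is not heavy is at
most $\sum_je^{-\xi\ell_j+o(n)}$, which is exponentially small.

Suppose now that (\ref{eq:ends}) holds and that all the $w_j$ are heavy.
Since $\Phi^{t_0}g\in E$, property (E1) bounds the conditional probability
of the whole word $w_1\cdots w_{J+1}$, given $(\omega_{<t_0},y_{t_0})$, by
\[
e^{-hN+o(n)}\le e^{\xi N+o(n)}\prod_{j=1}^{J+1}p(w_j).
\]
Keep $(\omega_{<t_0},y_{t_0})$ fixed, and sum this bound over the words
which satisfy (\ref{eq:hit2}). Sum first over $w_1,\dots,w_J$, using
(\ref{eq:small}), and then over $w_{J+1}$. The total is at most
$e^{\xi N+o(n)}\delta^{\eta/8}\le e^{-\eta n/16+o(n)}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(1)]
Let $Z$ have dimension less than $d$. There are $\eta>0$ and sets $Z_n$,
each a union of at most $e^{(d-\eta)n}$ balls of radius $e^{-n}$, such that
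every point of $Z$ lies in infinitely many $Z_n$. Theorem \ref{thm:key}
with $Z_n(w)=Z_n$ gives $\tilde\mu(\Omega\cap(Z\times L))=0$. Countably
many sets $\Omega$ cover the support of $\tilde\mu$.
\end{proof}

\section{Convergence of orbit averages}

In this section we prove parts (2) and (3) of Theorem \ref{thm:general}.
We treat all slopes $|s|\le R$ at once. For part (2), take $R=0$ and
$b_0=\mathrm{Id}$, and take the integer $j$ of Lemma \ref{lem:slice} to be
$0$ throughout.

It is enough to use countably many test functions, each invariant under
some compact open subgroup $K$ of the product of the non-archimedean
factors. Fix one of them. After subtracting a constant and scaling, we have
a uniformly continuous $K$-invariant function $f$ with $\int f\dd m_X=0$
and $|f|\le1$. For an interval $I$ put
\[
c_t=a_tb_{st},\qquad
\Delta_s(x,I)=\Bigl|\frac1{|I|}\int_If(c_tx)\dd t\Bigr|.
\]

The estimates below take place on $K\backslash X$. By strong approximation
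this space is $G_\infty/\Gamma_0$, where $G_\infty$ is the product of the
archimedean factors and $\Gamma_0$ is an irreducible lattice. The group
$G_1$ has a spectral gap on $L^2_0(G_\infty/\Gamma_0)$, see \cite{KM,KS}.
For a probability density $\beta$ on $G_1$ put
$Q_\beta\varphi(x)=\int\varphi(gx)\beta(g)\dd g$. Spectral transfer
\cite{Ne} bounds the norm of $Q_\beta$ on $L^2_0$ by a fixed positive power
of its norm in the regular representation. By the Kunze--Stein inequality
the latter is at most $C\|\beta\|_{3/2}\le C\|\beta\|_\infty^{1/3}$. So
there is $\vartheta>0$ with
\begin{equation}\label{eq:gap}
\|Q_\beta\|_{L_0^2}\le C\|\beta\|_\infty^{\vartheta}
\quad\text{for every }\beta.
\end{equation}

Let $O_\delta$ be the $\delta$-ball about the identity in $G_1$. Let $N$ be
the subgroup of $G_1$ expanded by $a_t$ and let $P$ be the opposite
parabolic. Denote their $\delta$-balls by $N_\delta$ and $P_\delta$; the
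latter symbol has this meaning only in the present paragraph. Conjugation
by $a_t$, $t\ge0$, does not expand $P$, and it multiplies the Haar measure
of $N$ by $e^{\chi t}$ for some $\chi>0$. Since $O_\delta$ is comparable
with $P_\delta N_\delta$, there is $\delta_0$ such that for
$\delta\le\delta_0$ and $t\ge0$,
\begin{gather*}
O_\delta^2\cap a_{-t}O_\delta^2a_t\subset P_{C\delta}\,a_{-t}N_{C\delta}a_t,\\
P_{\delta/C}\,a_tN_{\delta/C}\subset O_\delta a_tO_\delta
\subset P_{C\delta}\,a_tN_{C\delta}.
\end{gather*}
Hence, with $C_2$ independent of $\delta$ and $t$,
\begin{equation}\label{eq:vol}
\frac{|O_\delta^2\cap a_{-t}O_\delta^2a_t|}{|O_\delta|}\le C_2e^{-\chi t},
\qquad
\frac{e^{\chi t}}{C_2}\le\frac{|O_\delta a_tO_\delta|}{|O_\delta|}
\le C_2e^{\chi t}.
\end{equation}

We first prove a large deviation bound for the Haar measure. The argument
compares the flow with a random walk, and then follows the Chernoff bound
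for walks on expanders \cite{Gi}.

\begin{lemma}\label{lem:ld}
For each $\eps>0$ there is $c>0$ such that, for all large $T$ and uniformly
in $s$,
\[
m_X\{x:\Delta_s(x,[0,T])>\eps\}\le e^{-cT}.
\]
\end{lemma}

\begin{proof}
Choose $M>1$ with $M^{\eps/3}\ge6C_2$. For $t_0>0$ let $D$ and $D'$ be the
sets on which $\Delta_s(x,[0,t_0])$ exceeds $\eps/4$ and $\eps/8$. By the
Howe--Moore theorem, $\Delta_s(\cdot,[0,t_0])\to0$ in $L^2$ as
$t_0\to\infty$, uniformly in $s$. Fix $t_0$ with
$M\,m_X(D')^{1/2}\le1$. Then fix $O=O_\delta$, $\delta\le\delta_0$, with
$OD\subset D'$. Finally let $A=a_\ell$, and let $Q$ be the operator which
averages over $OAO$. By (\ref{eq:gap}) and (\ref{eq:vol}) we can fix $\ell$
so that $M\|Q\|_{L^2_0}\le1$. None of these choices depends on $s$.

Let $J=\lceil T/\ell\rceil$ and
$\mathcal N(x)=\#\{0\le i<J:c_{i\ell}x\in D\}$. Suppose that
$\Delta_s(x,[0,T])>\eps$ and that $T$ is large. Then $c_tx\in D$ for a set
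of $t\in[0,T]$ of measure at least $\eps T/2$. So the mean of
$\mathcal N(c_tx)$ over $t\in[0,\ell]$ is at least $\eps J/3$. By the
inequalities of Jensen and Markov, the measure in the lemma is at most
$M^{-\eps J/3}\int M^{\mathcal N}\dd m_X$. It is thus enough to prove
\begin{equation}\label{eq:moment}
\int M^{\mathcal N}\dd m_X\le(3C_2)^J.
\end{equation}

Let $\varphi_i(x)$ equal $M$ if $b_{si\ell}x\in D'$, and $1$ otherwise.
Since $OD\subset D'$,
\[
\int M^{\mathcal N}\dd m_X\le|O|^{-J}\int_X\int_{O^J}
\prod_{i=0}^{J-1}\varphi_i(w_iA^ix)\dd w_0\cdots\mathrm dw_{J-1}\dd m_X(x).
\]
Keep $w_0$, and substitute $y=w_0x$ and $g_i=w_iAw_{i-1}^{-1}$ for
$1\le i<J$. This substitution preserves the measure. We have $g_i\in OAO$
and $w_iA^ix=g_i\cdots g_1y$, so the integrand no longer involves $w_0$.

For given $g_1,\dots,g_{J-1}$, both $w_0$ and
$w_{J-1}=g_{J-1}\cdots g_1w_0A^{1-J}$ must lie in $O$. This confines $w_0$
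to a translate of $O^2\cap A^{1-J}O^2A^{J-1}$. By (\ref{eq:vol}),
\begin{align*}
\int M^{\mathcal N}\dd m_X
&\le C_2e^{-\chi\ell(J-1)}\Bigl(\frac{|OAO|}{|O|}\Bigr)^{J-1}
\int\varphi_0Q\varphi_1Q\cdots\varphi_{J-1}Q1\dd m_X\\
&\le C_2^J\prod_{i=0}^{J-1}\|\varphi_iQ\|_{L^2\to L^2}.
\end{align*}
Splitting a function into its mean and its part in $L^2_0$ gives
$\|\varphi_iQ\|\le\|\varphi_i\|_2+M\|Q\|_{L_0^2}\le3$. This proves
(\ref{eq:moment}).
\end{proof}

Next we pass from $m_X$ to a single $G_1$-orbit. From now on $O$ is a fixed
ball about the identity in $G_1$ with $O^4\subset O_{\delta_0}$.

\begin{lemma}\label{lem:slice}
Let $0<\eps<1$ and $R\ge0$. There is $\xi\in(0,\eps)$ with the following
property, where $I_n=[n,(1+\xi)n]$. Let $\Omega\subset X$ be relatively
compact. Suppose that $|s|\le R$, and that $b^jx\in\Omega$ for some integer
$j$ with $|j-sn|\le\xi n$. Then for large $n$, uniformly in $x$, $s$ and
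$j$,
\[
|\{g\in O:\Delta_s(gx,I_n)>2\eps\}|\le e^{-cn}.
\]
\end{lemma}

\begin{proof}
Put $x_1=b^jx$ and $D=\{y:\Delta_s(b_{sn-j}y,[0,\xi n])>\eps\}$. By Lemma
\ref{lem:ld}, $m_X(D)\le e^{-c\xi n}$. We have
$c_{n+t}gx=c_tb_{sn-j}a_ngx_1$. For $0\le t\le\xi n$, conjugation by
$c_tb_{sn-j}$ expands by at most $e^{C\xi n}$, where $C$ does not depend on
$\xi$. So there is $C_3$, independent of $\xi$, with the following property
for $\rho=e^{-C_3\xi n}$ and large $n$. If $\Delta_s(gx,I_n)>2\eps$, then
$wa_ngzx_1\in D$ for all $w\in O_\rho$ and all $z$ in the $\rho$-ball of
$L\cap G_\infty$.

Let $w$, $z$, $g'$ and $g''$ be independent and uniform in these two balls,
in $O^2$ and in $O$. The uniform measure on $O$ is at most a constant times
the law of $g'g''$. Hence the measure in the lemma is at most
\[
C\int(Q_\beta1_D)\,\psi\dd m_X
\le C\bigl(m_X(D)+\|Q_\beta\|_{L^2_0}\|\psi\|_\infty\bigr),
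\]
where $\beta$ is the density of $wa_ng'$ on $G_1$ and $\psi$ is the density
of $g''zx_1$ on $K\backslash X$.

Since $x_1\in\Omega$, we have $\|\psi\|_\infty\le C\rho^{-\dim G_\infty}$.
The value of $wa_ng'$ confines $g'$ to a translate of
$O^4\cap a_{-n}O^4a_n$. So $\|\beta\|_\infty\le C\rho^{-d}e^{-\chi n}$ by
(\ref{eq:vol}). By (\ref{eq:gap}), the second term above is exponentially
small once $\xi$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(2) and (3)]
Fix $\eps$ and $R$, and take $\xi$ from Lemma \ref{lem:slice}. Let
$\mathcal U\subset L$ be a neighborhood of the identity whose elements
change $f$ by at most $\eps$. Let $\Omega$ be as in Section 3, with
$\Omega\Omega^{-1}$ small in terms of $\mathcal U$ and $O$. Put $n'=C_4n$,
where $C_4\ge2R$ is a large integer.

Let $\mathcal Z_n$ be the set of $x\in\Omega$ for which there are
$s\in n^{-2}\Z\cap[-R,R]$ and $j\in\Z$ with
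\begin{equation}\label{eq:bad}
|j-sn|\le\xi n,\qquad b^jx\in\Omega,\qquad\Delta_s(x,I_n)>4\eps .
\end{equation}
For a word $w$ of length $2n'$, let $Z_{n'}(w)$ be the set of values of
$y_0$ at the points of $\mathcal Z_n$ with
$(\omega_{-n'},\dots,\omega_{n'-1})=w$. We show that Theorem \ref{thm:key}
applies to these sets.

Fix $w$ and one of the polynomially many pairs $(s,j)$. Suppose that
$x,x'\in\Omega$ both have the word $w$ and both satisfy (\ref{eq:bad}) for
this pair. Regard them as elements of $G$, and write $x'=zgx$ with
$g\in G_1$ and $z\in L$. By (\ref{eq:return}), $b^\tau zb^{-\tau}$ is the
$L$ component of an element of $\Omega\Omega^{-1}$ for
$\tau=\tau_{n'}\ge n'$, for $\tau=0$ and for $\tau=\tau_{-n'}\le-n'$. In an
eigenbasis, each matrix entry of $b_tzb_{-t}-\mathrm{Id}$ has absolute
value monotone in $t$. So $b_{st}zb_{-st}\in\mathcal U$ for $0\le t\le2n$,
and therefore $\Delta_s(gx,I_n)>3\eps$.

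If $C_4$ is large, it follows that $\Delta_s(g'x,I_n)>2\eps$ and $g'\in O$
for all $g'$ within $e^{-n'}$ of $g$. Keep $x$ fixed and let $x'$ vary.
Lemma \ref{lem:slice} bounds the measure of the $e^{-n'}$-neighborhood of
the resulting values of $y_0$. After summing over $(s,j)$, the
$e^{-n'}$-neighborhood of $Z_{n'}(w)$ has measure at most $e^{-cn}$. Thus
$Z_{n'}(w)$ is covered by $e^{(d-\eta)n'}$ balls of radius $e^{-n'}$ for
large $n$, with $\eta>0$ independent of $n$ and $w$.

By Theorem \ref{thm:key}, almost every $x\in\Omega$ lies in only finitely
many $\mathcal Z_n$. By the ergodic theorem, for almost every $x$, all
large $n$ and all $|s|\le R$, some $j$ satisfies the first two conditions
of (\ref{eq:bad}). Changing $s$ by $n^{-2}$ changes $\Delta_s(x,I_n)$ by
$o(1)$. Hence for almost every $x\in\Omega$ and all large $n$,
\[
\Delta_s(x,I_n)\le5\eps\qquad\text{for all }|s|\le R .
\]
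Now cover $[0,T]$ by intervals $I_{n_i}$ with
$n_{i+1}=\lceil(1+\xi)n_i\rceil$. The part which is left over has length at
most $\xi T+o(T)$. So $\limsup_T\Delta_s(x,[0,T])\le6\eps$ for all
$|s|\le R$. To finish, cover the support of $\mu$ by countably many sets
$\Omega$, and let $\eps\to0$ and $R\to\infty$ along sequences.
\end{proof}

\section{Applications to quotients of $SL_2(\R)\times L$}

\begin{proof}[Proof of Theorems \ref{thm:host} and \ref{thm:dim}]
By the arithmeticity theorem of Margulis \cite{Ma}, the pair $(G,\Gamma)$
is of the kind considered in Theorem \ref{thm:general}. The field $F$ is
totally real, and $\mathbf G$ is the norm one group of a quaternion algebra
which splits at exactly two real places.

The ergodic components of $\mu$ for $b=b_1$ are permuted by the flow $b_t$,
so they all have entropy $h_\mu(b_1)>0$. They are non-degenerate by Lemma
\ref{lem:entropy}. Apply Theorem \ref{thm:general} to them, with $a_t$ and
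with $a_{-t}$. Equation (\ref{eq:average}) follows by dominated
convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Take $F=\Q$, $\mathbf G=SL_2$ and $S=\{\infty,p\}$. If $Z\subset SL_2(\R)$
is the preimage of a set $Y_0\subset Y$, then $\mathrm{pr}^{-1}(Y_0)$ is the
image of $Z\times SL_2(\Z_p)$, and $Z$ has the same dimension as $Y_0$. So
the first two assertions follow from Lemma \ref{lem:entropy} and Theorem
\ref{thm:general}. The set in the last assertion is compact and
$b$-invariant. By the first assertion it carries no ergodic measure of
positive entropy, and the variational principle applies.
\end{proof}

\begin{remark}
Equidistribution of a geodesic in $Y$ implies that the continued fraction
expansion of its endpoint has the Gauss--Kuzmin statistics, see \cite{SW}.
So in Theorem \ref{thm:hecke} almost every endpoint is continued fraction
normal.
\end{remark}

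The variational principle also gives a topological form of Theorems
\ref{thm:host} and \ref{thm:dim}.

\begin{corollary}
In the setting of Theorem \ref{thm:host}, let $X_0\subset X$ be a compact
$b_t$-invariant set with positive topological entropy. Then $X_0$ contains
a point which is equidistributed under $a_t$. Moreover, the preimage of
$X_0$ in $G$ projects onto a set of Hausdorff dimension $3$ in the first
factor.
\end{corollary}

We end by showing that the hypotheses cannot simply be dropped.

\begin{example}
A $b_t$-ergodic measure on a compact orbit of the diagonal group of
$SL_2(\R)\times SL_2(\R)$ has zero entropy. It violates the conclusions of
Theorems \ref{thm:host} and \ref{thm:dim}.

For larger groups positive entropy is not enough. Let $F$ be a real
quadratic field and let $\mathbf G=SL_3$. Take
$b=\mathrm{diag}(e,e^{-1},1)\in G_2$, and let $\mu$ be the Haar measure on
the closed orbit of the upper left copy of $SL_2(\R)\times SL_2(\R)$. Then
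$\mu$ is ergodic and has positive entropy, but $\tilde\mu$ is carried by
$Z\times G_2$ for a set $Z$ of dimension $3<8$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AG} M. Aka and S. Gonen Cohen, \emph{Equidistribution of Hecke
neighbours and continued fraction patterns}, arXiv:2611.15558.

\bibitem{BHZ} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy
for self-similar measures}, arXiv:2409.08061.

\bibitem{BdS} Y. Benoist and N. de Saxc\'e, \emph{A spectral gap theorem in
simple Lie groups}, Invent. Math. 205 (2016).

\bibitem{BG} J. Bourgain and A. Gamburd, \emph{On the spectral gap for
finitely-generated subgroups of $SU(2)$}, Invent. Math. 171 (2008).

\bibitem{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum
limits}, Comm. Math. Phys. 233 (2003).

\bibitem{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, \emph{Local
spectral gap in simple Lie groups and applications}, Invent. Math. 208
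(2017).

\bibitem{DFSU} T. Das, L. Fishman, D. Simmons and M. Urba\'nski,
\emph{Extremality and dynamically defined measures, part I: Diophantine
properties of quasi-decaying measures}, Selecta Math. 24 (2018).

\bibitem{E} M. Einsiedler, \emph{Applications of measure rigidity of
diagonal actions}, Proceedings of the International Congress of
Mathematicians, Hyderabad, 2010.

\bibitem{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine
approximations on fractals}, Geom. Funct. Anal. 21 (2011).

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant
measures and the set of exceptions to Littlewood's conjecture}, Ann. of
Math. 164 (2006).

\bibitem{EL} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on
locally homogeneous spaces}, in Homogeneous flows, moduli spaces and
arithmetic, Clay Math. Proc. 10, 2010.

\bibitem{Gi} D. Gillman, \emph{A Chernoff bound for random walks on
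expander graphs}, SIAM J. Comput. 27 (1998).

\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Equidistribution from
fractal measures}, Invent. Math. 202 (2015).

\bibitem{Ho} B. Host, \emph{Nombres normaux, entropie, translations},
Israel J. Math. 91 (1995).

\bibitem{Jo} A. Johnson, \emph{Measures on the circle invariant under
multiplication by a nonlacunary subsemigroup of the integers}, Israel J.
Math. 77 (1992).

\bibitem{JR} A. Johnson and D. Rudolph, \emph{Convergence under $\times q$
of $\times p$ invariant measures on the circle}, Adv. Math. 115 (1995).

\bibitem{JoR} T. Jordan and A. Rapaport, \emph{Dimension of ergodic
measures projected onto self-similar sets with overlaps}, Proc. Lond. Math.
Soc. 122 (2021).

\bibitem{KS} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for
compact quotients of products of $PSL(2,\R)$}, J. Eur. Math. Soc. 11
(2009).

\bibitem{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows
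on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary
sequences of matrices}, in Lyapunov exponents, Lecture Notes in Math. 1186,
1986.

\bibitem{L} E. Lindenstrauss, \emph{Invariant measures and arithmetic
quantum unique ergodicity}, Ann. of Math. 163 (2006).

\bibitem{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

\bibitem{Ne} A. Nevo, \emph{Spectral transfer and pointwise ergodic
theorems for semi-simple Kazhdan groups}, Math. Res. Lett. 5 (1998).

\bibitem{Ru} D. Rudolph, \emph{$\times2$ and $\times3$ invariant measures
and entropy}, Ergodic Theory Dynam. Systems 10 (1990).

\bibitem{dS} N. de Saxc\'e, \emph{A product theorem in simple Lie groups},
Geom. Funct. Anal. 25 (2015).

\bibitem{Shi} R. Shi, \emph{Convergence of measures under diagonal actions
on homogeneous spaces}, Adv. Math. 229 (2012).

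\bibitem{SW} D. Simmons and B. Weiss, \emph{Random walks on homogeneous
spaces and Diophantine approximation on fractals}, Invent. Math. 216
(2019).

\end{thebibliography}

\end{document}
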